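# Rationality is not a derived invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth complex projective fourfolds $X$ and $Y$ with equivalent derived categories such that $X$ is rational and $Y$ is not stably rational. The variety $Y$ is unirational and has nonzero Brauer group. Both are compactified Jacobians of a net of genus two curves on a cubic scroll.

## 1. Introduction

We work over $\mathbb C$ and write $D^b(V)$ for the bounded derived category of coherent sheaves on $V$. Much work aims to detect the rationality of a variety from its derived category; see the surveys [Ku, AB]. This raises a basic question.

> If $X$ and $Y$ are smooth projective varieties, $D^b(X)\simeq D^b(Y)$, and $X$ is rational, must $Y$ be rational, or at least stably rational?

### Previous results

The answer is yes in dimension at most two, by Castelnuovo's criterion and the derived invariance of the plurigenera and the irregularity [Hu, PS]. It is also yes when $-K_X$ is ample (Bondal–Orlov [BO]) or big (Kawamata [Ka]), since $Y$ is then birational to $X$. Uehara [Ue] and Lesieutre [Le] found non-isomorphic derived equivalent varieties among rational surfaces and threefolds, but all of their examples are rational.

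The closest negative results concern varieties that are far from rational. Addington [Ad] showed that derived equivalent Calabi–Yau threefolds can have different Brauer groups. Addington, Antieau, Frei and Honigs [AAFH] showed that the existence of a rational point is not a derived invariant, using torsors under abelian varieties and hyperkähler fourfolds.

To my knowledge, the question was open in every dimension at least three, and no two derived equivalent rationally connected complex varieties were known to lie in different stable birational classes.

### New results

Let $S\subset\mathbb P^4$ be the smooth cubic scroll, with hyperplane class $H$. The curves in $|2H|\cong\mathbb P^{11}$ have arithmetic genus two.

**Theorem 1.** *Let $B\subset|2H|$ be a general plane. Let $X$ and $Y$ be the moduli spaces of $H$-stable one-dimensional sheaves on $S$ whose Fitting support belongs to $B$, with Euler characteristic $1$ and $-2$ respectively. Then $X$ and $Y$ are smooth connected projective fourfolds, and:*

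1. *there is a $\mathbb C$-linear exact equivalence $D^b(Y)\simeq D^b(X)$;*
2. *$X$ is rational;*
3. *$Y$ is unirational, and $\operatorname{Br}(Y)$ contains an element of order two. In particular, $Y$ is not stably rational.*

Here "general" refers to a dense Zariski open set of planes, so $B$ can be chosen over $\mathbb Q$.

**Corollary 2.**

1. *In every dimension $n\ge4$, none of the following is a derived invariant of smooth projective unirational varieties: rationality, stable rationality, retract rationality, universal $\mathrm{CH}_0$-triviality, and the Artin–Mumford invariant $H^3(-,\mathbb Z)_{\rm tors}$.*
2. *For every $r\geq 1$, the rational variety $X^r$ is derived equivalent to varieties in at least $r+1$ different stable birational classes.*
3. *The class $[X]-[Y]$ in the Grothendieck ring of varieties is not annihilated by any power of $\mathbb L=[\mathbb A^1]$.*

Kuznetsov and Shinder [KS, Conjecture 1.6] conjectured that (3) cannot happen for simply connected derived equivalent varieties. Meinsma [Me] disproved this with hyperkähler varieties. Part (3) shows that it fails even when one of the varieties is rational. The question above is not settled here in dimension three.

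### The idea and its sources

Our construction has a parallel in a computation of Donagi, Ovrut, Pantev and Waldram [DOPW]. They consider involutions $\tau=t_\zeta\circ\alpha$ of a rational elliptic surface, where $\alpha$ preserves the zero section and $t_\zeta$ is translation by a section with $\alpha(\zeta)=-\zeta$. They show that, away from certain fibre components, the Fourier–Mukai conjugate of $\tau^*$ acts as $\alpha^*$ followed by tensoring with a line bundle [DOPW, §7]. Thus the transform removes the translation from the geometric part of the action.

A similar picture holds for our genus two Jacobians. Over a double cover of $B$, our curves acquire two conjugate points $p,p'$. Let $J$ be their Jacobian fibration, $\alpha$ the deck involution, and $\zeta=p-p'$. Then $X$ and $Y$ are birational to $J/\alpha$ and $J/(t_\zeta\circ\alpha)$. The Fourier–Mukai transform turns $t_\zeta$ into a line bundle twist, which a theta bundle absorbs. So the derived category does not see the translation. We show that the Brauer group does. The proofs are written directly on $X$ and $Y$ and do not depend on this description.

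On the generic fibre, the equivalence is that of [AAFH, Theorem 2]; see also [ADM]. The extension of the kernel to singular curves follows ideas of Esteves–Kleiman [EK] and Arinkin [Ar], developed for reducible curves in [MRV]. The dimension argument in §5 is that of Bridgeland–Maciocia [BM]. Our family contains reducible curves, and we give a direct proof of the equivalence.

The new ingredient is a family with three properties at once. It is a net on a rational surface, which makes $X$ rational. Its curve class is divisible by two, which produces a Brauer class on $Y$. Finally, it avoids all strictly semistable sheaves, so that $Y$ is smooth and the class is unramified.

## 2. The curves and the moduli spaces

We have $S\cong\mathbb F_1$. Let $\rho:S\to\mathbb P^1$ be the ruling, $f$ its fibre class, and $e$ the $(-1)$-curve. Then
$$H=e+2f,\qquad -K_S=2e+3f=2H-f .$$
For $C\in|2H|$ we have
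$$C^2=12,\qquad H\cdot C=6,\qquad \omega_C=\mathcal O_C(f),\qquad \chi(\mathcal O_C)=-1 .$$

Call $C$ *good* if it has one of the following types.

* **Type I.** $C$ is integral, with at worst nodes and ordinary cusps.
* **Type II.** $C=E\cup R$, where $R$ is a fibre of $\rho$ and $E\in|-K_S|$ is a smooth elliptic curve meeting $R$ transversally in two points.

**Lemma 3.** *The non-integral members of $|2H|$ lie in a closed subset of dimension $9$. The members that are not good lie in a closed subset of dimension at most $8$.*

*Proof.* The curves containing a fibre of $\rho$ form the image of $|f|\times|-K_S|=\mathbb P^1\times\mathbb P^8$. A general such curve has type II, by Bertini's theorem. The others therefore lie in a closed set of dimension at most $8$.

A non-integral curve containing no fibre is a sum of two sections, of classes $e+if$ and $e+(4-i)f$ with $0\le i\le4$. Since $\dim|e+if|=2i$, these curves form a set of dimension at most $8$.

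Since $\rho_*\mathcal O(H)=\mathcal O(1)\oplus\mathcal O(2)$, each member of $|2H|$ has an equation
$$A_2u^2+2A_3uv+A_4v^2=0,$$
where $u,v$ are fibre coordinates and $A_i$ is a form of degree $i$ on $\mathbb P^1$. If the curve is integral, the $A_i$ have no common zero. The curve is then a double cover of $\mathbb P^1$, locally given by $w^2=\delta$ with $\delta=A_3^2-A_2A_4$. It is good unless $\delta$ has a zero of order at least four.

Fix the position of such a zero, with affine coordinate $x=0$.

* If $A_2(0)\ne0$, then $A_2$ and $A_3$ determine $A_4$ modulo $x^4$. This leaves $3+4+1=8$ parameters.
* If $A_2(0)=0$, then $A_3(0)=0$ and $A_4(0)\neq0$. The congruence $A_2\equiv A_3^2/A_4 \pmod{x^4}$ determines $A_2$. This leaves at most $3+5=8$ parameters.

Moving the zero adds one parameter and projectivizing removes one. ∎

A *rank one sheaf* on a good curve $C$ means a torsion-free coherent sheaf of rank one on every component. Equivalently, it is a pure one-dimensional sheaf on $S$ with Fitting support $C$. At a node or ordinary cusp $p$, its stalk is isomorphic to $\mathcal O_{C,p}$ or to the maximal ideal $\mathfrak m_p$.

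Let $\chi\in\{1,-2\}$, and let $F$ be a rank one sheaf with $\chi(F)=\chi$. Stability is measured by the slope, which is the Euler characteristic divided by $H\cdot c_1$. In type I, $F$ is always stable. In type II, let $F^R$ be the largest subsheaf supported on $R$, and put $F_R=(F|_R)/\text{torsion}$. The only nonzero proper saturated subsheaves of $F$ are $F^R$ and $\ker(F\to F_R)$. As $H\cdot R=1$, the sheaf $F$ is semistable if and only if
$$\chi(F^R)\le \chi/6\le\chi(F_R).\tag{1}$$
Since $\chi/6\notin\mathbb Z$, every semistable sheaf on a good curve is stable.

Let $\mathcal M_\chi$ be the projective moduli space of semistable one-dimensional sheaves on $S$ with $c_1=2H$ and Euler characteristic $\chi$. Fitting support gives a morphism $h:\mathcal M_\chi\to|2H|$. We use the following standard facts about the stable locus [HL, Chapter 4].

* Universal sheaves exist étale locally. The obstruction to a global universal sheaf is a Brauer class.
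* Two flat families over a scheme $Z$ with the same classifying map differ by a line bundle from $Z$. The automorphisms of such a family are the units on $Z$.
* If $\operatorname{Ext}^2_S(F,F)=0$, the moduli space is smooth at $[F]$, with tangent space $\operatorname{Ext}^1_S(F,F)$.

For stable $F$, a general anticanonical section gives an injection $F\otimes\omega_S\to F$ that is not surjective. Composing it with any map $F\to F\otimes\omega_S$ gives a non-surjective endomorphism of $F$, which must be zero. By Serre duality, $\operatorname{Ext}^2_S(F,F)=0$. Since $\chi(F,F)=-12$, the stable locus is smooth of pure dimension $13$.

A general plane $B\subset|2H|$ therefore has the following properties.

* **(B1)** Every member of $B$ is good, and only finitely many have type II.
* **(B2)** The projective schemes $X=h^{-1}(B)\subset\mathcal M_1$ and $Y=h^{-1}(B)\subset\mathcal M_{-2}$ consist of stable sheaves and are smooth of pure dimension four.
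* **(B3)** $B$ has no base points and contains a Lefschetz pencil.

Indeed, (B1) follows from Lemma 3. Then (B2) follows from Kleiman's transversality theorem applied to the stable loci. Property (B3) holds because $2H$ is very ample.

Fix such a plane. Let $\pi:\mathcal C\to B$ be the universal curve; we also write $\pi$ for its base changes. Let $U\subset B$ be the dense open set of smooth curves. Over $U$, the spaces $X$ and $Y$ are the relative Picard schemes of degrees $2$ and $-1$.

## 3. Flat charts

Let $M$ be $X$ or $Y$, let $\chi$ be the corresponding Euler characteristic, and put $k=17-\chi$. The $k$-fold fibre power $\mathcal C^k$ over $B$ is flat over $B$, with Cohen–Macaulay fibres and integral generic fibre. It is thus integral and Cohen–Macaulay, of dimension $k+2$.

Consider the open set of tuples $(p_1,\dots,p_k)$ in which no singular point of the curve occurs twice. On the universal curve over this set, let $\mathcal I_i$ be the ideal sheaf of the section $p_i$. Each $\mathcal I_i$ is flat over the base. Near any point, at most one of them fails to be invertible. Hence the sheaves
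$$\mathcal F_i=\mathcal I_1\otimes\cdots\otimes\mathcal I_i\otimes\mathcal O(3H),\qquad 0\le i\le k,$$
are flat families of rank one sheaves. Moreover, $\mathcal F_{i-1}$ is invertible near the section $p_i$.

The fibres of $\mathcal F_k$ have Euler characteristic $17-k=\chi$. Let $T$ be the open set where they are stable, and let
$$\kappa:T\longrightarrow M$$
be the classifying map. Both $T$ and $\kappa$ are invariant under permutations of the points.

**Lemma 4.** *The morphism $\kappa$ is flat and surjective.*

*Proof.* Let $[F]\in M$ have support $C$, and put $F^\vee=\mathcal Hom_C(F,\mathcal O_C)$.

*Vanishing.* A nonzero section of $F(-jH)$ generates a subsheaf $\mathcal O_D$, where $D$ is $C$, $E$ or $R$. This subsheaf has slope at least $-1/6$. For $j\ge1$ this contradicts stability, since $F(-jH)$ has slope $\chi/6-j<-1/6$. Thus $H^0(F(-jH))=0$ for $j\geq1$.

As $|H-f|$ has no base points, $F\otimes\omega_C(-mH)$ embeds in $F((1-m)H)$. Duality on the Gorenstein curve $C$ gives
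$$H^1(F^\vee(mH))=H^0(F\otimes\omega_C(-mH))^*=0\qquad(m\ge2).$$
By Castelnuovo–Mumford regularity, $F^\vee(3H)$ is globally generated. Also
$$\dim\operatorname{Hom}(F(-3H),\mathcal O_C)=-\chi(F\otimes\omega_C(-3H))=16-\chi=k-1.\tag{2}$$

*Surjectivity.* Take a general map $s:F(-3H)\to\mathcal O_C$. By global generation and Bertini's theorem, $s$ is injective, has only simple zeros on the smooth locus, and is an isomorphism at the singular points where $F$ is invertible.

Suppose that $F_p\cong\mathfrak m_p$ at a singular point $p$. Every map $F_p\to\mathcal O_{C,p}$ lands in $\mathfrak m_p$, since a surjection would be an isomorphism. By Nakayama's lemma, having image exactly $\mathfrak m_p$ is a nonempty open condition on the fibre of $F^\vee$ at $p$. A general $s$ satisfies it.

Thus $s$ identifies $F(-3H)$ with the ideal of a reduced finite subscheme. Its length is $k$, by comparing Euler characteristics. So $[F]$ lies in the image of $\kappa$.

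*Flatness.* If $(p_1,\dots,p_k)\in\kappa^{-1}[F]$, then the ideal $\prod I_{p_i}$ is the image of a nonzero map $F(-3H)\to\mathcal O_C$. This ideal determines the tuple up to order. By (2), the fibre has dimension at most $k-2=\dim T-\dim M$. A morphism from a Cohen–Macaulay variety to a smooth variety with fibres of the expected dimension is flat [Ma, Theorem 23.1]. ∎

Let $M^\circ\subset M$ be the open set of sheaves that are invertible on their support. Its preimage in $T$ consists of the tuples of smooth points.

**Lemma 5.** *The variety $M$ is irreducible and flat over $B$. Every fibre $M_b$ is a reduced surface in which $M_b^\circ$ is dense, and $M_b$ is integral if $C_b$ is. The canonical bundle $\omega_M$ is pulled back from $B$.*

*Proof.* The variety $T$ is irreducible and flat over $B$, and $T_b$ is open in $C_b^k$. All assertions except the last therefore follow from Lemma 4.

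The geometric generic fibre of $h:M\to B$ is an abelian surface. So $\omega_M$ is represented by a divisor that does not dominate $B$. By flatness, each component of this divisor maps onto an integral curve $D\subset B$. The scheme $h^{-1}(D)$ is flat over $D$, and by (B1) all but finitely many of its fibres are integral. It is therefore integral, and the component equals $h^*D$. ∎

## 4. The kernel

From now on $\kappa:T\to X$ denotes the chart for $X$, so $k=16$. Put
$$W=X\times_BY,\qquad W^\circ=(X^\circ\times_BY)\cup(X\times_BY^\circ),$$
and let $j:W^\circ\hookrightarrow W$ be the inclusion. The scheme $W$ has pure dimension six. The complement of $W^\circ$ lies over $B\setminus U$, and its fibres have dimension at most $1+1$ by Lemma 5. So it has codimension at least three.

Choose universal sheaves $\mathcal F$ and $\mathcal G$ étale locally on $X$ and $Y$. Over $W^\circ$, the product $\mathcal F\otimes\mathcal G$ is a flat family of sheaves on the curves, with Euler characteristic
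$$\chi(F\otimes G)=\chi(F)+\chi(G)-\chi(\mathcal O_C)=1-2+1=0.\tag{3}$$
Consider the line bundle
$$\Theta=\bigl(\det R\pi_*(\mathcal F\otimes\mathcal G)\bigr)^{-1}.\tag{4}$$
Different choices of $\mathcal F$ and $\mathcal G$ are locally isomorphic, and the isomorphisms are unique up to units on the base. A unit $\lambda$ acts on (4) by $\lambda^{-\chi(F\otimes G)}$, which equals $1$ by (3). The local line bundles therefore glue canonically to a line bundle $\Theta$ on $W^\circ$. Its pullback to any scheme carrying families $\mathcal F,\mathcal G$ is given by (4). No global universal sheaf is needed.

Define
$$P=j_*\Theta .$$

**Lemma 6.** *The sheaf $P$ is coherent and flat over $Y$. There is a line bundle $N$ on $T$ such that, for every $y=[G]\in Y_b$, the restriction $P_y$ of $P$ to $X_b\times\{y\}$ satisfies*
$$\kappa^*P_y\cong N|_{T_b}\otimes (G^{\boxtimes k})|_{T_b}.\tag{5}$$
*In particular, $P_y$ is torsion-free on $X_b$ and invertible on $X_b^\circ$.*

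*Proof.* Let $Y'\to Y$ be an étale cover carrying a universal sheaf $\mathcal G$. Put $Z=T\times_BY'$. The natural map $q:Z\to W$ is faithfully flat. Put $Z^\circ=q^{-1}(W^\circ)$, and let $\mathrm{ev}_i:Z\to\mathcal C\times_BY'$ send $(p_1,\dots,p_k,y)$ to $(p_i,y)$.

At a point of $Z^\circ$, either all the $p_i$ are smooth points or $G$ is invertible. In both cases $\mathcal G$ is invertible near every section $p_i$. Over $Z^\circ$ we thus have exact sequences of flat families
$$0\to\mathcal F_i\otimes\mathcal G\to\mathcal F_{i-1}\otimes\mathcal G\to p_{i*}\bigl(p_i^*\mathcal F_{i-1}\otimes \mathrm{ev}_i^*\mathcal G\bigr)\to0 .$$
Set
$$N=\bigotimes_{i=1}^kp_i^*\mathcal F_{i-1},\qquad N'=\bigl(\det R\pi_*\mathcal G(3H)\bigr)^{-1},\qquad \mathcal H=\bigotimes_{i=1}^k\mathrm{ev}_i^*\mathcal G .$$
Here $N$ is a line bundle on $T$, $N'$ is a line bundle on $Y'$, and $\mathcal H$ is a coherent sheaf on $Z$. Taking determinants of cohomology gives
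$$q^*\Theta\cong(N\otimes N'\otimes\mathcal H)|_{Z^\circ}.$$

The scheme $Z$ is open in the $k$-fold fibre power of $\mathcal C\times_BY'$ over $Y'$, and $\mathcal H$ is the external tensor power of $\mathcal G$ over $Y'$. Hence $\mathcal H$ is flat over $Y'$, with fibres $G^{\boxtimes k}$. Each $G$ has depth one at every closed point of its curve, so these fibres have depth $k$ at every closed point. As $Y'$ is smooth, $\mathcal H$ is a maximal Cohen–Macaulay sheaf on $Z$.

The complement of $Z^\circ$ has codimension at least three, so $\mathcal H$ is the direct image of its restriction to $Z^\circ$. Flat base change now gives
$$q^*P\cong N\otimes N'\otimes\mathcal H .$$
All the assertions follow by faithfully flat descent and restriction to fibres. ∎

## 5. The derived equivalence

We first show that $P_y$ remembers $G$, by restricting it to suitable copies of the curve.

**Lemma 7.** *Let $C=C_b$ and $x\in X_b^\circ$. There are smooth points $p_1,\dots,p_k$ of $C$ such that:*

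* *the formula $\gamma(p)=(p,p_2,\dots,p_k)$ defines a morphism $\gamma:C\to T_b$;*
* *$\kappa\gamma(p_1)=x$;*
* *$\kappa\gamma(C^{\rm sm})$ meets every connected component of $X_b^\circ$.*

*Proof.* By Lemma 4, $x=\kappa(p_1,\dots,p_k)$ for some smooth points $p_i$. In type I, every rank one sheaf is stable and $X_b^\circ$ is irreducible, so we are done.

Suppose $C=E\cup R$ has type II. If a line bundle $F$ has degree $d$ on $R$, then $\chi(F^R)=d-1$ and $\chi(F_R)=d+1$. By (1), a line bundle with $\chi=1$ is stable exactly when $d\in\{0,1\}$. The locus with given $d$ is the image under $\kappa$ of the irreducible variety
$$(R\setminus E)^{3-d}\times(E\setminus R)^{13+d}.$$
These two loci are therefore connected, and they cover $X_b^\circ$.

Our tuple has points on both components. Reorder it so that $p_1\in R$ if $x$ has $d=0$, and $p_1\in E$ if $x$ has $d=1$. Then
$$L=\mathcal O_C(3H-p_2-\dots-p_k)$$
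has degree $1$ on $R$. For a smooth point $p$, the bundle $L(-p)$ has $d=0$ if $p\in R$ and $d=1$ if $p\in E$. So it is stable, and both values of $d$ occur.

Finally, let $p$ be one node and $p'$ the other. For $F=I_p\otimes L$ we have $F^R=L|_R(-p-p')$ and $F_R=L|_R(-p)$. Their Euler characteristics are $0$ and $1$, so (1) holds. Thus $\gamma$ maps all of $C$ into $T_b$. ∎

From now on we regard $P$ as a sheaf on $X\times Y$, and each $P_y$ as a sheaf on $X$.

**Lemma 8.** *We have $\operatorname{Hom}(P_y,P_y)=\mathbb C$, and $\operatorname{Hom}(P_{y_1},P_{y_2})=0$ for $y_1\ne y_2$.*

*Proof.* Let $y_i=[G_i]$, and let $\varphi:P_{y_1}\to P_{y_2}$ be nonzero. The supports must meet, so $y_1$ and $y_2$ lie over the same point $b$. The surface $X_b$ is reduced, $X_b^\circ$ is dense, and $P_{y_2}$ is torsion-free on $X_b$. Hence $\varphi$ is nonzero on the fibre at some $x\in X_b^\circ$.

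Take $\gamma$ as in Lemma 7. By (5),
$$(\kappa\gamma)^*P_{y_i}\cong\gamma^*N\otimes G_i .$$
So $\varphi$ induces a map $G_1\to G_2$ that is nonzero at $p_1$. These sheaves are stable with the same Hilbert polynomial, so $y_1=y_2$.

Now $\varphi$ acts on $X_b^\circ$ as multiplication by a regular function. This function satisfies a nonzero polynomial over $\mathbb C$, because $\operatorname{End}(P_{y_1})$ is finite-dimensional. It is therefore locally constant. It is constant on $\kappa\gamma(C^{\rm sm})$, because $\operatorname{End}(G_1)=\mathbb C$. By Lemma 7 it is constant on $X_b^\circ$. Torsion-freeness shows that $\varphi$ is a scalar. ∎

By Lemma 5,
$$P_y\otimes\omega_X\cong P_y\qquad\text{for all }y\in Y.\tag{6}$$

**Lemma 9.** *If $y_1\ne y_2$, then $\operatorname{Ext}^i_X(P_{y_1},P_{y_2})=0$ for all $i$.*

*Proof.* Using the projections from $X\times Y\times Y$, define the perfect complex
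$$Q=R\mathrm{pr}_{23*}\,R\mathcal Hom(\mathrm{pr}_{12}^*P,\mathrm{pr}_{13}^*P)$$
on $Y\times Y$. Since $P$ is flat over $Y$, the derived fibre of $Q$ at $(y_1,y_2)$ is $R\operatorname{Hom}_X(P_{y_1},P_{y_2})$. Let $Q'$ be the restriction of $Q$ to the complement of the diagonal. We must show that $Q'=0$.

By Lemma 8, Serre duality and (6), the fibres of $Q'$ have no cohomology in degrees $0$ and $4$. Thus $Q'$ is locally represented by a complex of finite free modules in degrees $1,2,3$.

If $y_1$ and $y_2$ lie over different points of $B$, the sheaves have disjoint supports and the fibre of $Q'$ vanishes.

Suppose they lie over the same point $b\in U$, and write $y_i=[G_i]$. By (4), $P_{y_i}$ is the line bundle of the theta divisor
$$\{F:H^0(F\otimes G_i)\neq0\}\subset X_b=\operatorname{Pic}^2(C_b).$$
These two divisors differ by a nonzero translation and define a principal polarization. So $P_{y_1}^{-1}\otimes P_{y_2}$ is a nontrivial element of $\operatorname{Pic}^0(X_b)$, and all its cohomology vanishes. The normal bundle of $X_b$ in $X$ is trivial, so each sheaf $\mathcal Ext^i_X(P_{y_1},P_{y_2})$ is a direct sum of copies of this line bundle. Again the fibre of $Q'$ vanishes.

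Hence $\operatorname{Supp}Q'$ lies in the part of $Y\times_BY$ over $B\setminus U$. This has dimension at most $1+2+2=5$, so it has codimension at least three in $Y\times Y$.

We now use the new intersection theorem [BH, §9.4]: if a complex $0\to F_s\to\dots\to F_0\to0$ of finite free modules over a Noetherian local $\mathbb C$-algebra $A$ is not exact and has homology of finite length, then $s\ge\dim A$. If $Q'\ne0$, localizing at a generic point of its support gives such a complex with $s=2$ and $\dim A\ge3$. This is a contradiction. ∎

**Proof of Theorem 1(1).** By (B2) and Lemma 5, $X$ and $Y$ are smooth connected projective fourfolds. Let $\Phi:D^b(Y)\to D^b(X)$ be the integral functor with kernel $P$. Then $\Phi(\mathcal O_y)=P_y$.

The Bondal–Orlov criterion [Hu, Proposition 7.1] says that $\Phi$ is fully faithful if $\operatorname{Hom}(P_y,P_y)=\mathbb C$ for all $y$, and $\operatorname{Ext}^i(P_{y_1},P_{y_2})=0$ unless $y_1=y_2$ and $0\le i\le\dim Y$. These conditions hold by Lemmas 8 and 9, since the $P_y$ are sheaves on a smooth fourfold.

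Bridgeland's criterion [Hu, Proposition 7.11] says that a fully faithful $\Phi$ is an equivalence if (6) holds. ∎

## 6. $X$ is rational and $Y$ is unirational

By (B3), the net defines a finite morphism $S\to\mathbb P^2$, and its members are the preimages of lines. Two general points $p,q\in S$ therefore lie on a unique member $C$ of $B$, and $C$ is smooth. This gives a rational map
$$\operatorname{Sym}^2S\dashrightarrow X,\qquad \{p,q\}\longmapsto\mathcal O_C(p+q).$$

The canonical map of $C$ is $\rho|_C$. If $\rho(p)\ne\rho(q)$, then $p+q$ is not canonical, so it is the only effective divisor in its class. Our map is thus injective on a dense open set. Both sides are irreducible of dimension four, so it is birational.

Now $\operatorname{Sym}^2S$ is birational to $\operatorname{Hilb}^2(\mathbb P^2)$. Sending a length two subscheme to the line it spans exhibits $\operatorname{Hilb}^2(\mathbb P^2)$ as the projectivization of a rank three vector bundle on the dual plane. So $X$ is rational, which proves Theorem 1(2).

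Similarly, there is a rational map
$$S\times S\dashrightarrow Y,\qquad (p,q)\longmapsto\mathcal O_C(p-2q).$$
For smooth $C$, the corresponding map $C\times C\to\operatorname{Pic}^{-1}(C)$ has differential of rank two whenever $p$ and $q$ have different canonical images. The rational map is therefore dominant, and $Y$ is unirational.

## 7. The Brauer class on $Y$

We need two parity statements.

**Lemma 10.** *Every line bundle on $\mathcal C_U$ has even degree on the fibres of $\mathcal C_U\to U$.*

*Proof.* Since $B$ has no base points, $\mathcal C\to S$ is a $\mathbb P^1$-bundle whose fibres are lines in $B$. So $\mathcal C$ is smooth, and $\operatorname{Pic}(\mathcal C)$ is generated by $\operatorname{Pic}(S)$ and $\pi^*\mathcal O_B(1)$. A class $D$ from $S$ has degree $2H\cdot D$ on $C_b$, and $\pi^*\mathcal O_B(1)$ has degree zero. Finally, restriction $\operatorname{Pic}(\mathcal C)\to\operatorname{Pic}(\mathcal C_U)$ is surjective. ∎

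Let $\iota:\mathcal C_U\to Y_U$ be the Abel map $p\mapsto\mathcal O_C(-p)$.

**Lemma 11.** *Let $b\in U$. If $\nu\in H^2(Y_b,\mathbb Z)$ is invariant under the monodromy of $\pi_1(U,b)$, then $\int_{C_b}\iota^*\nu$ is even.*

*Proof.* We first recall why the monodromy representation on $H_1(C_b,\mathbb C)$ is irreducible. We may take $b$ on the Lefschetz pencil given by (B3). Its vanishing cycles span $H_1(C_b,\mathbb C)$, since $H_1(S,\mathbb C)=0$, and they are conjugate up to sign [Vo, Chapters 2–3]. A nonzero invariant subspace pairs nontrivially with some vanishing cycle. By the Picard–Lefschetz formula it contains that cycle, and hence all of them.

The Abel map identifies $H^2(Y_b,\mathbb Z)$ with the group of integral alternating forms on $H_1(C_b,\mathbb Z)$, compatibly with monodromy. By Schur's lemma, an invariant form is a scalar multiple of the intersection form. The scalar is an integer, because the intersection form is unimodular. Thus $\nu=m\theta$, where $m\in\mathbb Z$ and $\theta$ is the class of the principal polarization. Since $C_b$ has genus two, $\int_{C_b}\iota^*\theta=2$. ∎

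Let $\beta\in\operatorname{Br}(Y)$ be the obstruction to a universal sheaf on $S\times Y$. It is defined on the whole smooth projective variety $Y$, because every point of $Y$ represents a stable sheaf.

**Proposition 12.** *The class $\beta$ has order two.*

*Proof.* Scalars act with weight $\chi=-2$ on the determinant of cohomology of a local universal sheaf. Hence $2\beta=0$.

Suppose $\beta=0$. Then there is a universal sheaf. Over $U$ it is a line bundle $\mathcal G$ on $\mathcal C_U\times_UY_U$.

Let $\Delta\subset\mathcal C_U\times_U\mathcal C_U$ be the diagonal. View $(1\times\iota)^*\mathcal G$ and $\mathcal O(-\Delta)$ as families parametrized by the second factor. Both have classifying map $\iota$. So
$$(1\times\iota)^*\mathcal G\cong\mathcal O(-\Delta)\otimes\mathrm{pr}_2^*A\tag{7}$$
for some line bundle $A$ on $\mathcal C_U$.

For $b\in U$ and $q\in C_b$, put
$$\nu_b=c_1\bigl(\mathcal G|_{\{q\}\times Y_b}\bigr)\in H^2(Y_b,\mathbb Z).$$
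This class does not depend on $q$, since $C_b$ is connected. Using local analytic sections of $\mathcal C_U\to U$, we see that it is locally constant in $b$. It is thus monodromy invariant, and $\int_{C_b}\iota^*\nu_b$ is even by Lemma 11.

On the other hand, restricting (7) to $\{q\}\times C_b$ gives
$$\int_{C_b}\iota^*\nu_b=-1+\deg(A|_{C_b}),$$
which is odd by Lemma 10. This is a contradiction. ∎

The Brauer group of a smooth complex projective variety is a stable birational invariant, and it vanishes for projective space (see [AM, AB]). Hence $Y$ is not stably rational. This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

A smooth projective unirational variety $V$ is simply connected and has $H^2(V,\mathcal O_V)=0$. Hence $H^1(V,\mathbb Z)=0$, the group $H^2(V,\mathbb Z)$ is torsion-free, and $\operatorname{Br}(V)\cong H^3(V,\mathbb Z)_{\rm tors}$. In particular,
$$H^3(X,\mathbb Z)_{\rm tors}=0,\qquad \Gamma:=H^3(Y,\mathbb Z)_{\rm tors}\neq0 .$$
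Also, external products of Fourier–Mukai equivalences are equivalences [Hu, Exercise 5.20].

**(1)** The unirational varieties $X\times\mathbb P^{n-4}$ and $Y\times\mathbb P^{n-4}$ are derived equivalent. The first is rational, and the second has Brauer group $\Gamma$. The claim follows from the standard implications for smooth complex projective varieties [AB]:
$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow\text{universally }\mathrm{CH}_0\text{-trivial}\Rightarrow\operatorname{Br}=0 .$$

**(2)** The varieties $Y^i\times X^{r-i}$, for $0\le i\le r$, are all derived equivalent. By the Künneth formula their Artin–Mumford invariants are the finite groups $\Gamma^i$, which have different orders.

**(3)** We use an observation of Ekedahl [Ek]. By Bittner [Bi], the Grothendieck group of varieties is generated by smooth projective varieties, subject to $[\emptyset]=0$ and the relations $[\mathrm{Bl}_ZV]-[D]=[V]-[Z]$, where $Z\subset V$ is smooth and $D$ is the exceptional divisor. By the blow-up and projective bundle formulas for integral cohomology,
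$$[V]\longmapsto\sum_i\log\bigl|H^i(V,\mathbb Z)_{\rm tors}\bigr|\;t^i$$
defines an additive map to $\mathbb R[t]$. It turns multiplication by $\mathbb L=[\mathbb P^1]-1$ into multiplication by $t^2$. The image of $[Y]-[X]$ has $t^3$-coefficient $\log|\Gamma|\ne0$. Therefore $\mathbb L^m([Y]-[X])\ne0$ for every $m\geq0$. ∎
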